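\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator{\fix}{Fix}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{exam}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{A genus inequality for the growth of periodic points on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Shub's growth rate problem asks whether the iterates of a $C^1$ self
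map of the $2$-sphere of degree $d$, $|d|\ge2$, must have
exponentially many distinct fixed points, at the rate $|d|$. We
record each periodic point by a pair of points on its orbit together
with a braid, and apply the Thom conjecture in $S^2\times S^2$. It
follows that the $n$-th iterate has at least $(\frac12-o(1))|d|^n$
fixed points, so the answer is affirmative.
\end{abstract}

\section{Introduction}

The Lefschetz formula counts fixed points with multiplicity, and a
single point may account for the whole sum. For the iterates of a
differentiable map, a classical theorem limits this possibility.

\begin{thm}[Shub-Sullivan \cite{SS}]\label{thm:SS}
Let $f$ be a $C^1$ self map of a closed manifold. If $x$ is an
isolated fixed point of every iterate of $f$, then the sequence
$\ind(f^n,x)$ is bounded. Consequently, if the Lefschetz numbers
$L(f^n)$ are unbounded, then $f$ has infinitely many periodic points.
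\end{thm}

Continuity alone is not enough. The map $z\mapsto 2z^2/|z|$ of the
Riemann sphere has $L(f^n)=1+2^n$, while its only periodic points are
$0$ and $\infty$. Since 1974 it has been asked whether, for $C^1$
maps, the number $\#\fix f^n$ of distinct fixed points satisfies the
{\em growth rate inequality}
\begin{equation}\label{eq:growth}
  \limsup_{n\to\infty}\frac1n\log^+\#\fix f^n \;\ge\;
  \limsup_{n\to\infty}\frac1n\log^+|L(f^n)|,
\end{equation}
see \cite{SS, Shub1}. The first case was singled out in Shub's 2006
ICM address \cite{Shub2}.

\begin{prob}[Shub]\label{prob:Shub}
Let $f:S^2\to S^2$ be a $C^1$ map of degree $2$. Is it true that
$\limsup\frac1n\log\#\fix f^n\ge\log2$?
\end{prob}

The difficulty is that the bound in Theorem \ref{thm:SS} depends on
the point. A periodic point at which the derivative of $f^n$ is the
identity can have any index, so one new orbit of each period might
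absorb the Lefschetz number. By a finer study of indices, Babenko and
Bogatyi \cite{BB} obtained a lower bound, linear in $n$, for the
number of points of period at most $n$. As far as we know, no
exponential bound for general maps has been available. Misiurewicz
and Przytycki \cite{MP} proved that a $C^1$ map of degree $d$ has
entropy at least $\log|d|$, but for noninvertible maps entropy need
not produce periodic points. A counterexample to the companion
entropy conjecture for $C^1$ self maps has recently been announced
\cite{OAI}.

Exponential growth on $S^2$ is known under additional hypotheses on
the dynamics. Pugh and Shub \cite{PS} and Misiurewicz
\cite{Misiurewicz} treated maps preserving the latitudes, and Graff,
Misiurewicz and Nowak-Przygodzki \cite{GMN1, GMN2} treated other
invariant foliations. Hern\'andez-Corbato and Ruiz del Portal
\cite{HR} considered maps whose periodic orbits are isolated as
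invariant sets. Further results concern certain maps with two
attracting fixed points \cite{HIPRVX} and certain branched coverings
with a completely invariant simply connected region \cite{IPRX}.

\medskip

Our approach resembles an idea from the work of Jiang and Zheng
\cite{JZ} on the forcing relation. They regard a finite invariant set
as one fixed point of an induced map of a symmetric product, and they
refine the Lefschetz number by attaching a braid to each such fixed
point. Their braids and their trace formula require a homeomorphism,
but these two steps have counterparts for noninvertible maps. Write
$n=a+b$ and record a fixed point $x$ of $f^n$ by the pair $(x,f^a(x))$
of points on its orbit. The pair is a fixed point of an induced map of
$S^2\times S^2$, and it is an intersection point of two embedded
spheres, the graph of $f^a$ and the transposed graph of $f^b$. Around
the intersection these spheres trace out a closed $2$-strand braid.
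The exponent of this braid may be huge, but when its strands are
oriented oppositely it bounds an annulus. So a map with few periodic
points gives a surface of small genus in $S^2\times S^2$, to which the
known genus bounds apply.

The argument needs regularity only along the periodic orbits.

\begin{defn}
A periodic orbit of a continuous map $f:S^2\to S^2$ is {\em tame} if
either $f$ is $C^1$ in a neighborhood of the orbit, or $f$ is locally
injective at every point of the orbit.
\end{defn}

All periodic orbits of a $C^1$ map are tame. We prove the following.

\begin{thm}\label{thm:main}
Let $f:S^2\to S^2$ be a continuous map of degree $d$, $|d|\ge2$, whose
periodic orbits are tame. Then for all integers $a,b\ge1$,
$$\#\fix f^{a+b} \;>\; \tfrac12\,(|d|^a-2)(|d|^b-2).$$
The factor $\frac12$ can be omitted if $f$ is $C^1$ and its Jacobian
determinant is everywhere $\ge0$ or everywhere $\le0$, and also if $f$
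is a branched covering without periodic critical points.
\end{thm}

Taking $a=\lfloor n/2\rfloor$, we get for every $C^1$ map of degree
$d$, $|d|\ge2$,
\begin{equation}\label{eq:liminf}
  \liminf_{n\to\infty}\frac{\#\fix f^n}{|d|^n}\ge\frac12 .
\end{equation}
This solves Problem \ref{prob:Shub}. The map $z\mapsto z^2$ shows that
\eqref{eq:liminf} is optimal up to the factor $2$, and that the second
statement of the theorem is asymptotically sharp. Combined with known
results of Nielsen theory, the theorem gives \eqref{eq:growth} on
every closed surface (Corollary \ref{cor:surface}).

\medskip

Section \ref{sec:surfaces} collects the facts about braids and
surfaces that we need. In Section \ref{sec:local} we attach a local
braid to each tame fixed point of a composite map and split the
Lefschetz number into two parts. Section \ref{sec:inequality} derives
a genus inequality for each part, and Section \ref{sec:proof} combines
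the two inequalities to prove Theorem \ref{thm:main}. Applications and
examples are given in the last section.

\section{Braids and surfaces}\label{sec:surfaces}

All surfaces in this section are smooth and oriented. Corners are
smoothed without further mention.

\subsection{Closed $2$-strand braids}

Let $\D\subset\C$ be the closed unit disk. Give the $4$-ball
$Q=\D\times\D$ the coordinates $(u,w)$ and the complex orientation.
For $j\in\Z$ let
$$T_j=\{(u,0)\mid |u|=1\}\cup\{(u,u^j/2)\mid |u|=1\}\subset\partial Q,$$
with both components oriented by $u$. This link is the closure of the
braid $\sigma_1^{2j}\in B_2$. Conjugation by $\sigma_1$ gives an
isotopy of $T_j$ which exchanges its two components.

\begin{lem}\label{lem:local}
Let $\varphi_1,\varphi_2:\D\to\intr\D$ be smooth maps which differ at
every point of $\partial\D$. Orient their graphs $G_1,G_2\subset Q$ by
$u$, and let $j$ be the algebraic intersection number of $G_1$ and
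$G_2$.

(1) The link $\partial G_1\cup\partial G_2$ is isotopic to $T_j$.

(2) The link $\partial G_1\cup(-\partial G_2)$ bounds an embedded
annulus in $Q$.

(3) The link $T_j$ bounds two embedded disks in $Q$ which meet
transversally in $|j|$ points, each having the sign of $j$.
\end{lem}

\begin{proof}
(1) The number $j$ is the winding number of $\varphi_2-\varphi_1$
along $\partial\D$. This winding number classifies the loops in the
space of ordered pairs of distinct points of $\intr\D$, and a homotopy
of such loops gives an isotopy of links.

(2) For $|u|=1$, join $(u,\varphi_1(u))$ to $(u,\varphi_2(u))$ by a
straight segment. These segments form an annulus with the required
oriented boundary. Push its interior into $\intr Q$.

(3) Choose distinct points $u_1,\dots,u_{|j|}\in\intr\D$ and put
$P(u)=2^{-|j|-1}\prod_i(u-u_i)$. Take the graphs of $0$ and $P$ if
$j\ge0$, and those of $0$ and $\overline P$ if $j<0$, and apply (1).
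\end{proof}

An {\em oriented band move} on a link in $S^3$ gives an oriented
cobordism in $S^3\times[0,1]$ with one saddle. Inserting a generator
$\sigma_i$ into a braid word is such a move on the closed braid. The
next lemma is an instance of the cutting and pasting of torus links
studied by Baader \cite{Baader}.

\begin{lem}\label{lem:band}
The connected sum of $T_{j_1},\dots,T_{j_c}$ along their first
components can be changed into $T_{j_1+\cdots+j_c}$ by $c-1$ oriented
band moves.
\end{lem}

\begin{proof}
Suppose $c=2$ and put $p=2j_1$, $q=2j_2$. The connected sum is the
closure of $\sigma_1^p\sigma_2^q\in B_3$. Insert $\sigma_1$ before the
last letter of the word $\sigma_1^p\sigma_2^{q-1}\sigma_2$. Since
$\sigma_2^r\sigma_1\sigma_2=\sigma_1\sigma_2\sigma_1^r$ for all
$r\in\Z$, the result is
$$\sigma_1^p\sigma_2^{q-1}\sigma_1\sigma_2
  =\sigma_1^{p+1}\sigma_2\sigma_1^{q-1}.$$
This braid is conjugate to $\sigma_1^{p+q}\sigma_2$, whose closure is
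$T_{j_1+j_2}$.

For $c>2$, shrink the remaining summands into a small ball away from
the band and make the same move. They are then all attached to one
component of $T_{j_1+j_2}$, which by symmetry may be called the first.
Now use induction.
\end{proof}

\subsection{Minimal genus}

The Thom conjecture was proved by Kronheimer and Mrowka \cite{KM}. We
use the following form of it. The case we need, a holomorphic curve of
nonnegative square in a K\"ahler surface, is already in \cite{MST}.

\begin{thm}[Ozsv\'ath-Szab\'o \cite{OS}]\label{thm:Thom}
A connected, embedded symplectic surface in a closed symplectic
$4$-manifold has minimal genus among the smoothly embedded, connected,
closed oriented surfaces in its homology class.
\end{thm}

Let $X=S^2\times S^2$, and let $e_1=[S^2\times\mathrm{pt}]$ and
$e_2=[\mathrm{pt}\times S^2]$ be the standard basis of $H_2(X;\Z)$.
The following consequence is well known. See \cite{Ruberman} for
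embedded surfaces and \cite{FS} for the treatment of double points.

\begin{lem}\label{lem:genus}
Let $\xi=pe_1+qe_2$ with $pq\ne0$, and orient $X$ so that
$\xi\cdot\xi>0$. Suppose $\xi$ is represented by an immersion of a
connected closed surface of genus $\gamma$, all of whose
self-intersections are negative transverse double points. Then
$$\gamma\ge(|p|-1)(|q|-1).$$
\end{lem}

\begin{proof}
Reverse the orientations of the factors, if necessary, so that
$p,q>0$. The product orientation then gives $\xi\cdot\xi=2pq>0$, so it
is the chosen one. Identify $X$ with $\CP^1\times\CP^1$.

Blow up the $N$ double points (see \cite[Section 2.2]{GS}). At a
negative double point the two sheets meet the exceptional sphere with
opposite signs, so their contributions to the homology class cancel.
We obtain an embedded surface of genus $\gamma$ which represents $\xi$
in $X\#N\overline{\CP^2}$. Regard this manifold as the complex blow-up
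of $X$ at $N$ points. A smooth complex curve of bidegree $(p,q)$
missing these points also represents $\xi$. It is connected and has
genus $(p-1)(q-1)$. Apply Theorem \ref{thm:Thom}.
\end{proof}

\section{Local braids of fixed points}\label{sec:local}

In this section and the next, $g,h:S^2\to S^2$ are continuous maps of
degrees $d_1,d_2$ with $|d_1|,|d_2|\ge2$. We study the fixed points of
$h\circ g$. Eventually $g$ and $h$ will be iterates of one map.

\subsection{Fixed points as intersections}

Consider the map
$$F:X\to X,\qquad F(x,y)=(h(y),g(x)).$$
Cyclic products of this kind go back to Fuller \cite{Fuller}, and they
serve in \cite{JZ} as the local models for the induced map of a
symmetric product. Define two spheres in $X$,
$$Z_1=\{(x,g(x))\mid x\in S^2\},\qquad
  Z_2=\{(h(y),y)\mid y\in S^2\},$$
oriented by $x$ and by $y$, respectively. The map $x\mapsto(x,g(x))$
is a bijection from $\fix(h\circ g)$ onto $\fix F=Z_1\cap Z_2$.
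Moreover,
\begin{equation}\label{eq:classes}
  [Z_1]=e_1+d_1e_2,\qquad [Z_2]=d_2e_1+e_2 .
\end{equation}
In the product orientation, $[Z_1]\cdot[Z_2]=1+d_1d_2=L(h\circ g)$.

\begin{rem}
When $g=h$, the two spheres have the same image in the second
symmetric product of $S^2$. The double points of
$x\mapsto[x,g(x)]$ are precisely the $g$-orbits of least period $2$.
Ordered pairs allow us to take $g\ne h$, and so to treat odd iterates.
\end{rem}

\begin{defn}
Let $x\in\fix(h\circ g)$ and $y=g(x)$. We call $x$ {\em tame} if one
of the following holds.

(T1) $g$ is $C^1$ near $x$ and $h$ is $C^1$ near $y$.

(T2) $h$ is injective near $y$.
\end{defn}

\subsection{Smoothing}

Near a tame intersection the spheres $Z_1$ and $Z_2$ are graphs over a
common disk. The next proposition preserves this property while making
the spheres smooth. A {\em box} is a copy of $Q=\D\times\D$ smoothly
embedded in $X$, together with its coordinates $(u,w)$.

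\begin{prop}\label{prop:box}
Suppose $\fix(h\circ g)$ is finite and consists of tame points. Then
there are smoothly embedded oriented spheres $S_1,S_2\subset X$ with
$[S_i]=[Z_i]$, and disjoint boxes $Q_x$, one for each
$x\in\fix(h\circ g)$, such that

(1) $S_1\cap S_2\subset\bigcup_x\intr Q_x$;

(2) $S_i\cap Q_x$ is the graph $w=\varphi_i(u)$ of a smooth map
$\varphi_i:\D\to\intr\D$, for $i=1,2$.

Put $\varepsilon(x)=1$ if the two graphs in $Q_x$ induce the same
orientation on the $u$-disk, and $\varepsilon(x)=-1$ otherwise. Then
we can also arrange the following, where $y=g(x)$.

(3) In case {\rm(T1)}, $\varepsilon(x)$ is the sign of $\det Dh(y)$ if
this determinant is nonzero, and may be prescribed at will if it is
zero. In case {\rm(T2)}, $\varepsilon(x)$ is the local degree of $h$
at $y$.
\end{prop}

\begin{proof}
We take for $S_1$ and $S_2$ the spheres defined like $Z_1$ and $Z_2$
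by smooth approximations $g'$ and $h'$ of $g$ and $h$. First we choose
a box around each point $(x,y)\in Z_1\cap Z_2$. The boxes can be made
arbitrarily small, hence disjoint.

Case (T1). Take oriented local coordinates $z_1$ and $z_2$ centered at
$x$ and $y$, and let $G=Dg(x)$, $H=Dh(y)$. Choose a real $2\times2$
matrix $\Lambda$ such that
$$\det(I+\Lambda G)>0,\qquad \det(H+\Lambda)\ne0.$$
If $H$ is invertible, take $\Lambda=0$. If $H$ is singular, there are
arbitrarily small $\Lambda$ giving $\det(H+\Lambda)$ either sign. Use
the coordinates $u=z_1+\Lambda z_2$, $w=z_2$ on $X$. The restrictions
of $u$ to $Z_1$ and $Z_2$ have derivatives $I+\Lambda G$ and
$H+\Lambda$ at $(x,y)$. By the inverse function theorem, in a
neighborhood of $(x,y)$ each $Z_i$ is the graph of a $C^1$ function
$w=\psi_i(u)$ with $\psi_i(0)=0$. Choose $R$ small, and then $r$ so
small that $|\psi_i(u)|<R$ for $|u|\le r$. Put
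$$Q_x=\{|u|\le r,\ |w|\le R\}.$$

Let $g'$ and $h'$ be $C^1$-close to $g$ and $h$ near the two
projections of $Q_x$. Then $S_i$ misses the face $|w|=R$, and the
Jacobian of $u$ on $S_i\cap Q_x$ has the same constant sign as on
$Z_i\cap Q_x$. Hence $u$ is a finite covering of the disk $|u|\le r$
by $S_i\cap Q_x$. Up to sign, its number of sheets is the algebraic
intersection number of $S_i$ with the disk $\{u=0\}\subset Q_x$, which
is the same as for $Z_i$. So there is one sheet. After rescaling $u$
and $w$ we have (2), and $\varepsilon(x)=\sgn\det(H+\Lambda)$.

Case (T2). By invariance of domain, $h$ is an open embedding near a
small closed round disk $\Delta_y$ centered at $y$. Choose a closed
round disk $\Delta_x$ centered at $x$ with
$\Delta_x\subset h(\intr\Delta_y)$ and
$g(\Delta_x)\subset\intr\Delta_y$. Put $Q_x=\Delta_x\times\Delta_y$.
Homeomorphisms of surfaces can be uniformly approximated by
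diffeomorphisms \cite{Moise, Munkres}, so we may take $h'$ to be a
smooth embedding near $\Delta_y$. For close approximations,
$g'(\Delta_x)\subset\intr\Delta_y$, and $h'(\partial\Delta_y)$ misses
$\Delta_x$ and winds around it as $h(\partial\Delta_y)$ does. Thus
$S_1\cap Q_x$ and $S_2\cap Q_x$ are the graphs of $g'$ and
$(h'|_{\Delta_y})^{-1}$ over $\Delta_x$, and $\varepsilon(x)$ is the
local degree of $h$.

Distinct fixed points $x$ have distinct images $y$, because $x=h(y)$.
So the local approximations are made on disjoint sets, and a partition
of unity extends them to smooth maps $g',h'$ uniformly close to $g,h$.
If these are close enough, then $[S_i]=[Z_i]$, and by compactness
$S_1\cap S_2$ lies in the neighborhood $\bigcup_x\intr Q_x$ of
$Z_1\cap Z_2$.
\end{proof}

The spheres $S_1$ and $S_2$ may meet in many points inside a box. Only
the number of boxes and the links on their boundaries will matter.

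\subsection{Splitting the Lefschetz number}

Fix spheres and boxes as in Proposition \ref{prop:box}. Let $j(x)$ be
the algebraic intersection number of $S_1$ and $S_2$ inside $Q_x$, in
the product orientation of $X$. This is the fixed point index
$\ind(h\circ g,x)$, since at a transverse intersection both signs are
given by $\det(I-HG)$, in the notation of the preceding proof. By
Lemma \ref{lem:local}, the spheres cut out a closed $2$-strand braid
on $\partial Q_x$, which we call the {\em local braid} of $x$. It has
linking number $j(x)$, and the sign $\varepsilon(x)$ tells whether its
strands run in the same or in opposite directions.

\begin{defn}
For $s=\pm1$, put
$$L_s=\sum_{x:\ \varepsilon(x)=s}j(x).$$
\end{defn}

These numbers are not homotopy invariants. Their sum, however, is
\begin{equation}\label{eq:sum}
  L_1+L_{-1}=[S_1]\cdot[S_2]=1+d_1d_2 .
\end{equation}

\section{A genus inequality for $L_{\pm1}$}\label{sec:inequality}

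We keep the notation and the assumptions of the last subsection. Put
$$k=\#\fix(h\circ g),\qquad \delta=\sgn(d_1d_2).$$
Note that $k\ge1$, since $1+d_1d_2\ne0$. We now turn the pair of
spheres into a single surface by changing it inside a few balls. The
use of genus bounds to restrict the intersections of surfaces is a
familiar device of $4$-dimensional topology, see for instance
\cite{Gilmer}.

\begin{prop}\label{prop:genus}
For $s=\pm1$,
$$(|d_1+s|-1)(|d_2+s|-1)\;\le\;k-2+\max(\delta L_s,\,1).$$
\end{prop}

\begin{proof}
Write $sS_2$ for $S_2$ with its orientation multiplied by $s$. By
\eqref{eq:classes}, the union $S_1\cup sS_2$ represents
$$\xi=(1+sd_2)e_1+(d_1+s)e_2 .$$
Both coefficients are nonzero and their product has sign $s\delta$,
because $|d_1|,|d_2|\ge2$. Give $X$ the product orientation multiplied
by $s\delta$. Then $\xi\cdot\xi>0$, and the intersection number of
$S_1$ with $sS_2$ inside $Q_x$ is $\delta j(x)$. Put $J=\delta L_s$.
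By Lemma \ref{lem:genus}, it suffices to represent $\xi$ by a
connected surface of genus at most $k-2+\max(J,1)$ with only negative
double points.

Conjugating $u$ or $w$ if necessary, we may assume that the
coordinates of each box are positively oriented and that $S_1\cap Q_x$
is oriented by $u$. Then $sS_2\cap Q_x$ is oriented by $u$ if and only
if $\varepsilon(x)=s$. Call such a box {\em coherent}, and let $c$ be
the number of coherent boxes.

In each of the other $k-c$ boxes, replace the two disks by the annulus
of Lemma \ref{lem:local}(2). Each replacement lowers the Euler
characteristic by $2$. It does not change the homology class, because
it takes place in a ball. If $c=0$, we have obtained a connected
embedded surface of Euler characteristic $4-2k$, that is, of genus
$k-1$, and we are done.

Suppose $c\ge1$. Join the coherent boxes in a chain by $c-1$ disjoint
arcs in $S_1$ which meet the boxes only at their end points. These
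arcs miss $S_2$, by Proposition \ref{prop:box}(1). Thicken each arc to
a thin $1$-handle which meets $S_1$ in a band and misses $S_2$. The
coherent boxes and the handles form a $4$-ball $B$, disjoint from the
other boxes. It meets $S_1$ in one disk and $S_2$ in $c$ disks. By
Lemma \ref{lem:local}(1), the oriented link cut out on $\partial B$ is
the connected sum of the links $T_{\delta j(x)}$, $\varepsilon(x)=s$,
along their first components.

Remove these $c+1$ disks. In a collar of $\partial B$, insert the
cobordism with $c-1$ saddles given by Lemma \ref{lem:band}. Its inner
end is $T_J$. Cap it off with the two disks of Lemma
\ref{lem:local}(3). We obtain an immersion of a closed oriented
surface $\Sigma$, still representing $\xi$, with
$$\chi(\Sigma)=4-2(k-c)-(c+1)-(c-1)+2=6-2k.$$
It has $|J|$ double points, all with the sign of $J$. The parts of
$S_1$ and $S_2$ that we have kept are spheres with holes, and every
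component of $\Sigma$ contains one of them. So $\Sigma$ has at most
two components.

If $J\le0$, join the components by a tube, if there are two. The
resulting connected surface has Euler characteristic at least $4-2k$,
hence genus at most $k-1$, and all its double points are negative.

If $J>0$, resolve each double point by replacing two small disks with
an annulus, respecting orientations. The result is embedded and has
Euler characteristic $6-2k-2J$. Every component of the cobordism
reaches $T_J$, and the two capping disks are now joined, so the part
of the surface inside $B$ is connected. It is attached to the
remaining parts of both $S_1$ and $S_2$. Hence the whole surface is
connected, and its genus is $k-2+J$.
\end{proof}

\section{Proof of main theorem}\label{sec:proof}

If $k$ is small, Proposition \ref{prop:genus} requires each of
$\delta L_1$ and $\delta L_{-1}$ to be nearly $|d_1d_2|$ or larger.
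This conflicts with \eqref{eq:sum}. The precise statement is the
following, of which Theorem \ref{thm:main} is a special case.

\begin{prop}\label{prop:composite}
Let $g,h:S^2\to S^2$ be continuous maps of degrees $d_1,d_2$, with
$|d_1|,|d_2|\ge2$, such that every fixed point of $h\circ g$ is tame.
Put $\Pi=(|d_1|-2)(|d_2|-2)$. Then
$$\#\fix(h\circ g)>\Pi/2 .$$
If the fixed point set is finite and the boxes can be chosen with
$\varepsilon$ constant, then $\#\fix(h\circ g)>\Pi$.
\end{prop}

\begin{proof}
We may assume that $k=\#\fix(h\circ g)$ is finite. Denote the left
side of the inequality in Proposition \ref{prop:genus} by $\gamma_s$.
Thus
$$\gamma_s=(|d_1|-1+s\sgn d_1)(|d_2|-1+s\sgn d_2)\ge\Pi .$$

Suppose first that $\delta L_s\le0$ for some $s$. Then
$k\ge\gamma_s+1>\Pi$. This case occurs whenever $\varepsilon$ is
constant, since one of the two sums $L_s$ is then empty.

Otherwise $\delta L_s\ge1$ for both values of $s$. Adding the two
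inequalities and using \eqref{eq:sum}, we get
$$2(|d_1|-1)(|d_2|-1)+2\delta=\gamma_1+\gamma_{-1}
  \le 2k-4+|d_1d_2|+\delta .$$
Therefore
$$2k\ge|d_1d_2|-2|d_1|-2|d_2|+6+\delta=\Pi+2+\delta>\Pi .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\fix f^{a+b}$ is finite. Take $g=f^a$ and $h=f^b$,
so that $d_1=d^a$ and $d_2=d^b$. Let $x\in\fix f^{a+b}$. If $f$ is
$C^1$ near the orbit of $x$, then (T1) holds at $x$. If $f$ is locally
injective along the orbit, then (T2) holds. Proposition
\ref{prop:composite} gives the first statement.

Suppose $f$ is $C^1$ and its Jacobian determinant is everywhere $\ge0$
or everywhere $\le0$. By the chain rule, $h$ also has one of these two
properties. Using (T1) at every fixed point, we can make $\varepsilon$
constant by Proposition \ref{prop:box}(3). Suppose instead that $f$ is
a branched covering without periodic critical points. Then (T2) holds
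at every fixed point, and the local degree of $h$ there is $\sgn d^b$.
Again $\varepsilon$ is constant. In both cases the second part of
Proposition \ref{prop:composite} applies.
\end{proof}

\section{Applications and examples}

On aspherical surfaces the growth rate inequality follows from Nielsen
theory, even for continuous maps. The sphere was the remaining case.

\begin{cor}\label{cor:surface}
The inequality \eqref{eq:growth} holds for every $C^1$ self map $f$ of
a closed connected surface $S$.
\end{cor}

\begin{proof}
Let $N$ denote the Nielsen number, so that $\#\fix f^n\ge N(f^n)$. If
$\chi(S)<0$, Jiang \cite{Jiang} proved that
$|L(\phi)-\chi(S)|\le N(\phi)-\chi(S)$ for every self map $\phi$ of
$S$. Hence $\#\fix f^n\ge|L(f^n)|-2|\chi(S)|$. The torus and the Klein
bottle are compact solvmanifolds, on which $N(\phi)\ge|L(\phi)|$ by
McCord \cite{McCord}. On the projective plane, and on the sphere when
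$|\deg f|\le1$, the Lefschetz numbers are bounded and there is nothing
to prove. In the remaining case $L(f^n)=1+d^n$ with $|d|\ge2$, and we
apply \eqref{eq:liminf}.
\end{proof}

There is also a local version of the theorem, for a plane map which
spreads a disk over itself several times.

\begin{cor}
Let $\Delta\subset\R^2$ be a closed round disk, and let
$f:\Delta\to\R^2$ be a continuous map which is $C^1$ on
$\intr\Delta$. Suppose that $f(\partial\Delta)$ misses $\Delta$ and
winds $d$ times around it, $|d|\ge2$. Then for all $a,b\ge1$, more than
$$\tfrac12(|d|^a-2)(|d|^b-2)-1$$
points have their whole forward orbit in $\Delta$ and are fixed by
$f^{a+b}$.
\end{cor}

\begin{proof}
Identify $S^2\setminus\intr\Delta$ with $\D$. Then
$f(\partial\D)\subset\{|z|\le\rho\}$ for some $0<\rho<1$. Choose a
continuous function $\lambda:[0,1]\to[0,1]$ which vanishes on
$[0,\rho]$ and has $\lambda(1)=1$. Extend $f$ over $\D$ by
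$f(rz)=\lambda(r)f(z)$ for $|z|=1$. The extension has degree $d$, is
constant near $0\in\D$, and satisfies $f^2(\D)=\{0\}$. So every
periodic orbit other than $\{0\}$ lies in $\intr\Delta$, and all
periodic orbits are tame. Apply Theorem \ref{thm:main}.
\end{proof}

The following examples test the hypotheses and the constants.

\begin{exam}
The map $z\mapsto2z^2/|z|$ is a branched covering of degree $2$, and
it is a local diffeomorphism away from $0$ and $\infty$. At these two
fixed points it is neither differentiable nor locally injective. Since
it has no other periodic points, tameness cannot be dropped from
Theorem \ref{thm:main}.
\end{exam}

\begin{exam}
For $m\ge2$, the rational map $z\mapsto z+z^{1-m}$ has degree $m$ and
its only fixed point is $\infty$. So smoothness and large degree alone
force nothing. It is essential in Proposition \ref{prop:composite}
that the map is a composite.
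\end{exam}

\begin{exam}
A factor of degree $2$ still forces nothing. For $m\ge2$, define
polynomials $A$ and $B$ of degree $m$ by
$$(1+\sqrt z)^{2m+1}=A(z)+\sqrt z\,B(z).$$
Then $A^2-zB^2=(1-z)^{2m+1}$. Since $A(1)\ne0$, the polynomials are
coprime, and $g=A/B$ has degree $m$. With $h(z)=z^2$ we have
$$h(g(z))-z=\frac{(1-z)^{2m+1}}{B(z)^2},$$
and $g(\infty)=2m+1$ is finite. Hence $z=1$ is the only fixed point of
$h\circ g$. Here $k=1$, $L_1=2m+1$ and $L_{-1}=0$, so both
inequalities of Proposition \ref{prop:genus} are equalities. In
particular, the factor $|d_2|-2$ in Proposition \ref{prop:composite}
cannot be replaced by $|d_2|-1$.
\end{exam}

\begin{exam}
Let $g$ and $h$ be rational maps of degrees $d_1,d_2\ge2$. The second
part of Proposition \ref{prop:composite} can be written
$$\#\fix(h\circ g)\ge(d_1d_2+1)-(2d_1-2)-(2d_2-2).$$
The right side is the Lefschetz number minus the numbers of critical
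points of $g$ and of $h$, counted with multiplicity. This agrees with
Fatou's principle that each attracting petal of a multiple fixed point
captures a critical orbit. Our proof gives the same bound for all
$C^1$ maps of these degrees with nonnegative Jacobian determinant,
whose critical sets may be infinite.
\end{exam}

We do not know whether the constant $\frac12$ in \eqref{eq:liminf} can
be raised to $1$ for maps whose Jacobian changes sign. The proof is
specific to surfaces in $4$-manifolds, and it does not decide the
growth rate inequality for spheres of higher dimension.

\end{document}
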